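\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Scalar Curvature, Laplace Spectrum and Stability of Flat Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Sobolev form of Gromov's stability conjecture for the Geroch theorem in every dimension $n\geq3$. Consider closed spin manifolds of unit volume with a uniform Sobolev inequality and with maps to the $n$-torus of nonzero degree and bounded energy. If the negative part of the scalar curvature tends to zero in $L^{n/2}$, then a subsequence converges to a flat torus in spectrum, in volume, and in the $L^1$ sense for the metric tensors outside sets of vanishing capacity. Under a Ricci lower bound this gives Gromov--Hausdorff stability.
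\end{abstract}
\maketitle

\section{Introduction}

Let $(M^n,g)$ be a closed connected Riemannian manifold with $n\geq3$. We write $\Sc_g=\Sc_g^+-\Sc_g^-$ for the splitting of its scalar curvature into positive and negative parts, and
\[
0=\lambda_0(M,g)<\lambda_1(M,g)\leq\lambda_2(M,g)\leq\cdots
\]
for the eigenvalues of $-\Delta$. Let $\T^n=(\R/2\pi\Z)^n$. Geroch conjectured that every metric of nonnegative scalar curvature on a torus is flat. Schoen--Yau proved this for $n\leq7$ with minimal hypersurfaces (see \cite{SY}), and Gromov--Lawson proved it in all dimensions with the Dirac operator.

\begin{theorem}[Gromov--Lawson, see \cite{GL}]\label{thm:GL}
If a closed spin manifold $(M^n,g)$ has $\Sc_g\geq0$ and admits a map of nonzero degree to $\T^n$, then it is a flat torus.
\end{theorem}

Gromov conjectured that this theorem is stable: suitably normalized tori with $\Sc_g\geq-\varepsilon$ should subconverge to flat tori as $\varepsilon\to0$, in a weak topology of Sobolev type (see \cite{Gromov}). Finding the normalization and the topology is part of the problem. Some normalization is necessary, since a large sphere can be attached through a thin neck at almost no cost in scalar curvature. Sormani proposed a version for the intrinsic flat distance (see \cite{Sormani}). However, the examples of Lee--Naber--Neumayer for $n\geq4$ and of Kazaras--Xu for $n=3$ show that the distance functions need not converge to flat ones (see \cite{LNN,KX}).

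Stability is known for warped, graphical and conformal families of metrics (see \cite{AHPPW,CKP,CL}). In dimension three, Stern's identity for harmonic maps \cite{Stern} has led to stability under Ricci curvature bounds (see \cite{ABK,HKMPR}), and to the theorem of Bryden--Chen under volume, isoperimetric and systolic bounds (see \cite{BC}). In all dimensions, Lee--Naber--Neumayer used the Ricci flow to prove stability in their $d_p$ sense when Perelman's entropy is almost Euclidean (see \cite{LNN}). The last two results are the closest to ours that we know. For spheres, Hirsch--Zhang proved the stability of Llarull's theorem by spinors (see \cite{HZ}).

\medskip

Our main result holds in all dimensions and allows an arbitrarily large Sobolev constant. Its only curvature assumption is an integral bound on $\Sc^-$ with the scale-invariant exponent. Put $2^*=2n/(n-2)$. The capacity of a set $Z\subset M$ is the infimum of $\|\varphi\|_{H^1}^2$ over functions with $\varphi\geq1$ near $Z$.

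\begin{theorem}\label{thm:main}
Let $\Lambda>0$, and let $(M_j^n,g_j)$ be closed connected spin manifolds of volume one. Suppose that $\|\Sc_{g_j}^-\|_{L^{n/2}}\to0$ and that
\begin{itemize}
\item every $u\in H^1(M_j)$, with mean value $\bar u$, satisfies
\begin{equation}\label{eq:S}
\|u-\bar u\|_{L^{2^*}}\leq\Lambda\|\nabla u\|_{L^2},
\end{equation}
\item there is a smooth map $f_j\colon M_j\to\T^n$ of nonzero degree with
\begin{equation}\label{eq:E}
\int_{M_j}|df_j|^2\leq\Lambda.
\end{equation}
\end{itemize}
Then there is a flat $n$-torus $(T,g_T)$ such that, along a subsequence,
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\lambda_k(M_j,g_j)\to\lambda_k(T,g_T)$ for every $k$;
\item there are open sets $U_j\subset M_j$, whose complements have capacity tending to zero, and smooth maps $F_j\colon U_j\to T$ with
\[
\int_{U_j}|F_j^*g_T-g_j|_{g_j}\longrightarrow0;
\]
\item $\vol(T)=1$, and $F_j$ is injective on a measurable set $A_j\subset U_j$ with $\vol(A_j)\to1$ and $\vol(F_j(A_j))\to1$.
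\end{enumerate}
\end{theorem}

Inequality \eqref{eq:S} follows from a uniform isoperimetric inequality with the Euclidean exponent, and it rules out thin necks. We use \eqref{eq:E} only to keep the dimension of the limit from dropping. Without it the spectra still converge to that of a flat torus of dimension at most $n$ (see Lemma~\ref{lemma:lattice}), and we do not know whether the dimension can be smaller.

For metrics on the torus itself, \eqref{eq:E} follows from a lower bound on the stable systole, which is the least stable norm of a nonzero class in $H_1(\T^n;\Z)$.

\begin{corollary}[Torus case]\label{cor:torus}
Let $g_j$ be metrics of volume one on $\T^n$ that satisfy \eqref{eq:S} and have stable systole at least $1/\Lambda$. If $\|\Sc_{g_j}^-\|_{L^{n/2}}\to0$, then the conclusions of Theorem~\ref{thm:main} hold.
\end{corollary}

These statements make no claim about distances, in keeping with the examples in \cite{LNN,KX}. A lower Ricci bound restores the convergence of distances, even when the volume collapses.

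\begin{corollary}\label{cor:ricci}
Given $n\geq3$ and $D,\eta>0$, there is $\varepsilon>0$ with the following property. Let $(M^n,g)$ be a closed connected spin manifold with a map of nonzero degree to $\T^n$. If
\[
\Ric_g\geq-(n-1)g,\qquad \operatorname{diam}(M,g)\leq D,\qquad \frac1{\vol(M)}\int_M\Sc_g^-\leq\varepsilon,
\]
then $(M,g)$ is within Gromov--Hausdorff distance $\eta$ of a flat torus of dimension between $0$ and $n$. If also $\vol(M)\geq v>0$ and $\varepsilon\leq\varepsilon(n,D,v)$, then $M$ is diffeomorphic to $\T^n$.
\end{corollary}

\subsection*{Difficulties of the main theorem}

Our starting point is an idea of J. Wang and B. Zhu, who proved hyperbolic rigidity for the sharp bottom spectrum under a scalar curvature bound (see \cite{WZ}, and \cite{BeC} for related work). In their argument, the higher index supplies almost-harmonic spinors, and the Lichnerowicz formula makes a nonnegative defect small in total. Recentering at a place where the defect is small then gives a spinor from which the missing Ricci curvature can be read. Their metric is fixed, so the limit spinor is smooth and can be differentiated. Our metrics vary and need not have a smooth limit. This causes three difficulties.

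First, the Ricci tensors need not be small in any norm. We let the spinor recover the Bochner inequality instead: the gradient of a function $v$ is close in $L^2$ to a field $X$ with $\|\nabla X\|\leq\|\Delta v\|$, up to a small error.

Second, one almost parallel spinor does not distinguish a torus from a Calabi--Yau manifold, and the topology that carries the degree might hide in a small set. We show that in this case the higher index would be pulled back from a lower-dimensional torus of characters, which is impossible. This produces a full almost parallel frame.

Third, the spectrum does not detect whether $M_j$ consists of several sheets over $T$, glued together at a very small scale. We recenter at a point where the defect is small at every scale, and count the sheets by the low eigenvalues of a harmonic oscillator. The Bochner inequality gives a spectral gap, so this count cannot change with the scale.

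\subsection*{Organization of the paper}
Section~\ref{sec:ingredients} constructs the spinor and proves the Bochner inequality and the index obstruction. Section~\ref{sec:proof} builds the frame and the limit torus, carries out the localization, and deduces Theorem~\ref{thm:main} and its corollaries.

\section{Analytic and topological ingredients}\label{sec:ingredients}

From now on $(M_j,g_j)$ are closed connected spin manifolds, and integrals are taken with respect to the volume measure normalized to have mass one. We assume \eqref{eq:S}, that $\|\Sc^-\|_{L^{n/2}}\to0$, and that $f_j\colon M_j\to\T^n$ is smooth of nonzero degree. We shall say when \eqref{eq:E} or $\vol(M_j)=1$ is used.

We pass to subsequences freely and often omit $j$. The symbol $\|\cdot\|$ denotes the $L^2$ norm, and the notations $s\to0$ and $s=o(1)$ for sections refer to this norm. A sequence of sections is called \emph{bounded} if it is bounded in $L^\infty$. The truncation $s/\max(1,|s|/K)$ of $s$ at height $K$ has covariant derivative of norm at most $|\nabla s|$.

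Inequality \eqref{eq:S} implies the Poincar\'e inequality $\|u-\bar u\|\leq\Lambda\|\nabla u\|$ and
\begin{equation}\label{eq:sob}
\|u\|_{L^{2^*}}\leq C\|u\|_{H^1}.
\end{equation}
By Kato's inequality, \eqref{eq:sob} also holds for sections of any bundle with a metric connection. It persists when $g$ is replaced by $r^{-2}g$, with $0<r\leq1$, and the measure is multiplied by $r^{-n}$. This rescaling preserves $\|\Sc^-\|_{L^{n/2}}$. The next proposition follows from \eqref{eq:sob} by Moser iteration and the Nash heat kernel bound (see \cite{SC}).

\begin{proposition}\label{prop:moser}
There is $C=C(n,\Lambda)$ such that, for every $\lambda\geq0$,
\begin{enumerate}
\item if $u\geq0$ and $-\Delta u\leq\lambda u$ weakly for the metric $r^{-2}g_j$, where $0<r\leq1$, then $\|u\|_{L^\infty}\leq C(1+\lambda)^{n/4}\|u\|$;
\item $(M_j,g_j)$ has at most $C(1+\lambda)^{n/2}$ eigenvalues in $[0,\lambda]$.
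\end{enumerate}
\end{proposition}

We next describe the index. Let $\widehat M\to M$ be the pullback of $\R^n\to\T^n$ under $f$, and let $\hat f\colon\widehat M\to\R^n$ be the lift of $f$. For $\chi\in\widehat\T:=\R^n/\Z^n$, let $L_\chi$ be the flat Hermitian line bundle whose sections are the functions on $\widehat M$ with
\[
s(m\cdot p)=e^{2\pi i\chi\cdot m}s(p),\qquad m\in\Z^n.
\]
Then $L_\chi\otimes L_{\chi'}=L_{\chi+\chi'}$. If $\theta\in\R^n$ represents $\chi$, then $e^{i\theta\cdot\hat f}$ is a unit section of $L_\chi$. These sections make the spaces $H_\chi=L^2(M;S\otimes L_\chi)$ of twisted spinors into a Hilbert bundle over $\widehat\T$.

Let $D_\chi$ be the Dirac operator on $H_\chi$. Its resolvent $R_\chi=(D_\chi+i)^{-1}$ is compact and norm continuous in $\chi$. The higher index
\[
\Ind(D)\in K_n(C^*\Z^n)=K^n(\widehat\T)
\]
is represented by the unitary $1-2iR_\chi$ when $n$ is odd. When $n$ is even, it is the difference class of the self-adjoint involutions $\gamma$ and $(1-2iR_\chi)\gamma$, where $\gamma$ is the grading. The families index theorem gives the following formula (see \cite{AS,APS,Lusztig}).

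\begin{proposition}\label{prop:index}
One has $\int_{\widehat\T}\operatorname{ch}\Ind(D)=\pm\deg f\neq0$. In particular, some $D_{\chi_0}$ has a nonzero kernel.
\end{proposition}

For a spinor $\phi$ twisted by a flat bundle, the Lichnerowicz formula and \eqref{eq:sob} give
\begin{equation}\label{eq:lich}
\|D\phi\|^2=\|\nabla\phi\|^2+\frac14\int\Sc\,|\phi|^2,
\qquad
\int\Sc^-|\phi|^2\leq o(1)\|\phi\|_{H^1}^2 .
\end{equation}
The factor $o(1)$ is independent of $\phi$, of the flat bundle and of the scale $r\leq1$.

\begin{proposition}\label{prop:spinor}
There are Lipschitz sections $\sigma$ of $S\otimes L_{\chi_0}$ with $|\sigma|\leq1$ whose defect
\[
q:=|\nabla\sigma|^2+|\Sc|\,|\sigma|^2+(1-|\sigma|)^2
\]
satisfies $\int q\to0$.
\end{proposition}

\begin{proof}
Take $\sigma_0\in\ker D_{\chi_0}$ with $\|\sigma_0\|=1$. By \eqref{eq:lich}, both $\|\nabla\sigma_0\|$ and $\int|\Sc||\sigma_0|^2$ tend to zero. The Poincar\'e inequality gives $|\sigma_0|\to1$. Let $\sigma$ be the truncation of $\sigma_0$ at height one.
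\end{proof}

The next proposition is our substitute for the Ricci identity used in \cite{WZ}. We state it locally and at an arbitrary scale. Note that passing from $g$ to $r^{-2}g$ does not increase $q$ pointwise.

\begin{proposition}\label{prop:bochner}
Use the metrics $r_j^{-2}g_j$, where $0<r_j\leq1$, and the corresponding measures. Let $\Omega_j\subset M_j$ be open sets with $\int_{\Omega_j}q\to0$, and fix $\tau>0$. Let $v,h$ be sections of flat Euclidean vector bundles $L$, supported in $\Omega$, with $v$ bounded in $L^\infty\cap H^1$ and $h$ bounded in $L^\infty\cap L^2$. Suppose that
\begin{equation}\label{eq:weak}
\Big|\int\langle\nabla v,\nabla w\rangle-\langle h,w\rangle\Big|
\leq\tau\|w\|_{H^1(\Omega)}+o(1)
\end{equation}
for every sequence $w\in H^1(M;L)$ bounded in $L^\infty$ and in $H^1(\Omega)$. Then there is a bounded sequence $X\in H^1(M;TM\otimes L)$ such that
\[
\|X-\nabla v\|\leq4\tau+o(1),\qquad
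\|\nabla X\|_{L^2(\Omega)}\leq\|h\|+\tau+o(1).
\]
\end{proposition}

\begin{proof}
Regard $E=S\otimes L_{\chi_0}$ as a real bundle, and let $D$ be the Dirac operator of $E\otimes_\R L$. Consider the forms
\[
a(\phi,\phi')=\int\langle\nabla\phi,\nabla\phi'\rangle+\Big(1+\frac{\Sc^+}4\Big)\langle\phi,\phi'\rangle,
\qquad
a_D(\phi,\phi')=\int\langle D\phi,D\phi'\rangle+\langle\phi,\phi'\rangle .
\]
By \eqref{eq:lich}, $(1-o(1))a\leq a_D\leq a$. Define $\Phi_0$ and $\Phi$ by
\[
a(\Phi_0,\cdot)=a_D(\Phi,\cdot)=\int\langle\sigma\otimes(h+v),\cdot\rangle .
\]
Both are bounded in the norm $\|\cdot\|_a$, and $\|\Phi-\Phi_0\|_a\to0$. Kato's inequality gives $(1-\Delta)|\Phi_0|\leq|h+v|$, so $\Phi_0$ is bounded by the maximum principle.

Hence $\phi:=\sigma\otimes v-\Phi_0$ is bounded in $L^\infty$ and in $\|\cdot\|_a$. Its contraction $w=\langle\sigma,\phi\rangle_E$ is a bounded section of $L$ with $\|w\|_{H^1(\Omega)}\leq\|\phi\|_a+o(1)$. We compute
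\[
\|\phi\|_a^2=a(\sigma\otimes v,\phi)-\int\langle h+v,w\rangle
=\int\big(\langle\nabla v,\nabla w\rangle-\langle h,w\rangle\big)+o(1).
\]
Indeed, the omitted terms are at most
\[
\int_\Omega|v||\nabla\sigma||\nabla\phi|+|\phi||\nabla\sigma||\nabla v|+\Sc^+|v||\sigma||\phi|
\leq C\Big(\int_\Omega q\Big)^{1/2}.
\]
Now \eqref{eq:weak} gives $\|\phi\|_a\leq\tau+o(1)$, and so $\|\sigma\otimes v-\Phi\|_a\leq\tau+o(1)$.

Define $c_\sigma\colon TM\otimes L\to E\otimes_\R L$ by $c_\sigma(Y\otimes\ell)=c(Y)\sigma\otimes\ell$. The Clifford relation gives $c_\sigma^*c_\sigma=|\sigma|^2$. Put $\psi=D\Phi$, which lies in $H^1$ by elliptic regularity. We have
\[
D(\sigma\otimes v)=c_\sigma(\nabla v)+D\sigma\otimes v,
\qquad
D\psi=\sigma\otimes h+(\sigma\otimes v-\Phi).
\]
Together with \eqref{eq:lich}, these identities yield
\[
\|\psi-c_\sigma(\nabla v)\|\leq\tau+o(1),
\qquad
\|\nabla\psi\|\leq\|h\|+\tau+o(1).
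\]

By \eqref{eq:sob}, $\psi$ is bounded in $L^{2^*}$. Its truncation $\psi'$ at some height $K$ independent of $j$ therefore satisfies $\|\psi'-\psi\|\leq\tau$. Set $X=c_\sigma^*\psi'$. Then
\[
|X|\leq K,\qquad |\nabla X|\leq|\nabla\psi|+K|\nabla\sigma|,\qquad
\big\|X-|\sigma|^2\nabla v\big\|\leq2\tau+o(1).
\]
To remove the factor $|\sigma|^2$, let $B=\|(1-|\sigma|)\nabla v\|$. Taking $w=(1-|\sigma|)^2v$ in \eqref{eq:weak} gives $B^2\leq\tau B+o(1)$. Hence $\|(1-|\sigma|^2)\nabla v\|\leq2\tau+o(1)$, which completes the proof.
\end{proof}

The last ingredient uses more of the index than its nonvanishing. Let $N(\chi)^2$ be the lowest eigenvalue of $\nabla^*\nabla$ on $L_\chi$, with $N\geq0$. The function $N=N_j$ is continuous and even, and $N(0)=0$. A \emph{ground state} is a corresponding eigensection $u$ with $\|u\|=1$. Ground states with $N\leq1$ are bounded, by Proposition~\ref{prop:moser}. If $N\to0$, the Poincar\'e inequality gives $|u|\to1$.

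\begin{proposition}\label{prop:subgroup}
Let $\delta_j\to0$ be positive. For all large $j$, the set $\{N_j\leq\delta_j\}$ contains no nontrivial one-parameter subgroup of $\widehat\T$.
\end{proposition}

\begin{proof}
Suppose that it contains one along a subsequence. The closure of that subgroup contains a circle subgroup $Z$, and $\widehat\T=\T'\times Z$ for a subtorus $\T'$ of dimension $n-1$.

For $t\in Z$ and large $j$, the lowest eigenvalue on $L_t$ is simple. Indeed, two orthogonal ground states $u,u'$ would give a function $u\overline{u'}$ of mean zero, with gradient tending to zero and modulus tending to one. This contradicts the Poincar\'e inequality. Complex line bundles over a circle are trivial, so we can choose ground states $u_t$ depending continuously on $t\in Z$. All estimates below are uniform in $t$ and in $\chi\in\T'$.

Testing the eigenvalue equation with $\varphi^2u_t$ gives $\|\varphi\nabla u_t\|\leq C\|\varphi\|_{H^1}$ for every real function $\varphi$. The set $\{|\nabla u_t|>\delta^{1/2}\}$ has measure at most $\delta$. Integrating separately over this set and its complement, and using \eqref{eq:sob}, we get
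\begin{equation}\label{eq:formsmall}
\int|\nabla u_t||\phi||\psi|\leq C(\delta^{1/2}+\delta^{1/n})\|\phi\|_{H^1}\|\psi\|_{H^1}.
\end{equation}

Let $u_t'$ be the truncation of $u_t$ at height one. Let $P\colon H_\chi\to H_{\chi+t}$ be multiplication by $u'_t$, and put $\rho=(1-|u_t'|^2)^{1/2}$. By \eqref{eq:lich}, all the resolvents $R$ and their adjoints are uniformly bounded from $L^2$ to $H^1$. Hence \eqref{eq:formsmall} shows that
\[
R_{\chi+t}P-PR_\chi=-R_{\chi+t}\,c(\nabla u_t')\,R_\chi
\]
tends to zero in operator norm. Since $\|\rho\|_{L^n}\to0$, so do $\rho R$ and $R\rho$, by \eqref{eq:sob}. The operators
\[
W=\begin{pmatrix}P&-\rho\\ \rho&P^*\end{pmatrix}
\colon H_\chi\oplus H_{\chi+t}\longrightarrow H_{\chi+t}\oplus H_\chi
\]
are unitary, norm continuous in $(\chi,t)$, and preserve the grading when $n$ is even. The preceding estimates say that
\[
W(R_\chi\oplus0)W^*-(R_{\chi+t}\oplus0)\longrightarrow0
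\]
in operator norm.

Sufficiently close unitaries, or involutions, define the same $K$-theory class. So for large $j$ the families $(\chi,t)\mapsto D_{\chi+t}$ and $(\chi,t)\mapsto D_\chi$ have the same index. The second family is pulled back from $\T'$, and its Chern character vanishes in degree $n$. This contradicts Proposition~\ref{prop:index}.
\end{proof}

\section{Proof of the stability theorem}\label{sec:proof}

\subsection{An almost parallel frame}

A bounded sequence of vector fields $Y$ is called \emph{almost parallel} if $\nabla Y\to0$. By the Poincar\'e inequality, the inner product of two such fields subconverges to a constant. We view an $n$-tuple of fields $e_1,\dots,e_n$ as a bundle map $e\colon M\times\R^n\to TM$, $e(\xi)=\sum\xi_ae_a$, with adjoint $e^*$. For a function $v$, the notation $e_av$ means $dv(e_a)$.

\begin{lemma}\label{lemma:frame}
There are smooth almost parallel fields $e_1,\dots,e_n$ such that
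\begin{enumerate}[label=\textup{(\alph*)}]
\item $e^*e\leq I$ everywhere, and $e^*e\to I$;
\item for every $\xi\in\R^n$ there are $\chi_j\in\widehat\T$ and bounded sections $s$ of $L_{\chi_j}$ with
\begin{equation}\label{eq:wave}
|s|\to1,\qquad \nabla s-is\,e(\xi)\to0.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Proposition~\ref{prop:bochner} applies to any sequence of ground states $u$ with $N\leq1$, taking $r=1$, $\Omega=M$, $h=N^2u$ and any $\tau>0$. Since the sequence is arbitrary, there are positive numbers $\delta=\delta_j\to0$ such that every ground state on $M_j$ with $N\leq1$ admits a field $X$ with
\begin{equation}\label{eq:uniform}
\|X-\nabla u\|\leq\delta^2,\qquad\|\nabla X\|\leq N^2+\delta^2.
\end{equation}
We regard $N$ as a function on $\R^n$. For each $\theta\in\R^n$, choose a ground state $u$ of $L_\theta$ and let $J(\theta)=\im(\bar u\nabla u)$, where the bar is complex conjugation. The eigenvalue equation gives $\divv J(\theta)=0$.

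\medskip
\emph{Claim.} Let $\theta,\theta'$ be sequences with $N(\theta)+N(\theta')=O(\delta)$. Then
\begin{enumerate}
\item $J(\theta)/\delta$ differs by $o(1)$ from an almost parallel field;
\item $\nabla u=iuJ(\theta)+o(\delta)$ and $\|J(\theta)\|=N(\theta)+o(\delta)$;
\item $N(\theta+\theta')=O(\delta)$ and $J(\theta+\theta')=J(\theta)+J(\theta')+o(\delta)$.
\end{enumerate}
\medskip

By \eqref{eq:uniform}, the field $X/\delta$ is bounded in $L^2$ and its covariant derivative tends to zero. Its length is thus $L^2$-close to a bounded constant. Truncation at a fixed height gives a bounded field $Y$ with $\nabla Y\to0$ and $\nabla u/\delta=Y+o(1)$. The field $\im(\bar uY)$ is almost parallel, which proves (1).

Next, multiply $\frac12\Delta|u|^2=|\nabla u|^2-N^2|u|^2$ by $|u|^2-1$ and integrate. Since $Y$ and $u$ are bounded and $|u|\to1$, we obtain
\[
\tfrac12\big\|\nabla|u|^2\big\|^2\leq\int\big||u|^2-1\big|\,(|\nabla u|^2+N^2|u|^2)=o(\delta^2).
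\]
Thus $\bar u\nabla u=iJ(\theta)+o(\delta)$, and (2) follows.

For (3), let $u,u',u''$ be the ground states for $\theta,\theta',\theta+\theta'$. The test section $uu'$ shows that $N(\theta+\theta')=O(\delta)$. Put
\[
z=uu'\overline{u''},\qquad Y'=\big(J(\theta)+J(\theta')-J(\theta+\theta')\big)/\delta.
\]
Then $z$ is a bounded function on $M$ with $|z|\to1$ and $\nabla z\to0$, so it is $L^2$-close to a constant of modulus one. By (2), $\nabla z/\delta=izY'+o(1)$. Since $Y'$ is divergence free,
\[
0=\delta^{-1}\int dz(Y')=i\int z|Y'|^2+o(1).
\]
By (1), $Y'$ is $L^2$-close to a bounded field. Hence $Y'\to0$, and the claim is proved.

\medskip
Now consider
\[
B=\{\theta\in\R^n: N(t\theta)\leq\delta\ \text{ for all }|t|\leq1\}.
\]
This is a closed neighborhood of $0$. If it were unbounded, it would contain a line. It is therefore compact for large $j$, by Proposition~\ref{prop:subgroup}.

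The claim holds for arbitrary sequences, so its errors are uniform on $B$. For $\theta\in B$ put $\ell(t)=J(t\theta)-tJ(\theta)$. For $0\leq t\leq\frac12$, part (3) gives
\[
\ell(t)=\tfrac12\ell(2t)+o(\delta),\qquad \ell(1-t)=-\ell(t)+o(\delta).
\]
Taking the supremum of the norms shows that $\ell=o(\delta)$ uniformly on $[0,1]$. Also $J(-\theta)=-J(\theta)+o(\delta)$.

Choose $\theta_1,\dots,\theta_n\in B$ maximizing $|\det(\theta_1,\dots,\theta_n)|$. By what we have shown,
\begin{equation}\label{eq:linear}
N\Big(\sum c_a\theta_a\Big)=O(\delta),\qquad
J\Big(\sum c_a\theta_a\Big)=\sum c_aJ(\theta_a)+o(\delta),
\end{equation}
uniformly for $c$ in bounded subsets of $\R^n$. Write $J(\theta_a)/\delta=Y_a+o(1)$ with $Y_a$ almost parallel. The Gram matrix of the $Y_a$ converges to a constant matrix.

If that matrix were singular, we would have $\sum c_aY_a\to0$ for some $c$ with $\max|c_a|=2$. By \eqref{eq:linear} and (2), $N(t\sum c_a\theta_a)=o(\delta)$ uniformly for $|t|\leq1$, so $\sum c_a\theta_a\in B$ for large $j$. Substituting this vector for a suitable $\theta_a$ would double the determinant. Hence the limiting Gram matrix is nonsingular.

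Constant linear combinations of the $Y_a$ now give fields with $e^*e\to I$. In each fiber, project $e$ to the nearest point of the convex set $\{e^*e\leq I\}$. This projection is $1$-Lipschitz, commutes with parallel transport, and changes $e$ by $o(1)$. By convexity, we can then approximate $e$ in $H^1$ by smooth sections of the same set. This proves (a).

Given $\xi$, use \eqref{eq:linear} to find $\theta$ with $N(\theta)=O(\delta)$ and $J(\theta)/\delta=e(\xi)+o(1)$. Let $u$ be its ground state and let $m=\lceil1/\delta\rceil$. Fix a smooth function $\zeta_0\colon\R\to[0,1]$ that vanishes on $(-\infty,\frac35]$ and equals one on $[\frac45,\infty)$. The section $s=\zeta_0(|u|)(u/|u|)^m$ of $L_{m\theta}$ satisfies
\[
\nabla s=is\,m|u|^{-2}J(\theta)+O(|\nabla u|)=is\,e(\xi)+o(1).
\]
This proves (b).
\end{proof}

We shall use that $\divv e_a\to0$ and $ee^*\to I$. For $v\in H^1$ and $\varphi\in H^1\cap L^\infty$, integration by parts also gives
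\begin{equation}\label{eq:commute}
\Big|\int(e_av)(e_b\varphi)-(e_bv)(e_a\varphi)\Big|\leq C\int|\varphi||\nabla v||\nabla e|.
\end{equation}

\subsection{Limits of low-energy functions}

Let $\varphi_{j,k}$ be real orthonormal eigenfunctions of $M_j$. We may assume that $\lambda_k(M_j)\to\lambda_k\in[0,\infty]$ for every $k$. By Proposition~\ref{prop:moser}, only finitely many $\lambda_k$ lie in any bounded interval. Set
\[
\cH=\ell^2(\{k:\lambda_k<\infty\}),\qquad Q(w)=\sum\lambda_k|w_k|^2,
\]
and let $\cH_\lambda$ be spanned by the coordinates with $\lambda_k=\lambda$.

As in \cite{KS}, we say that $w_j\in L^2(M_j)$ converges to $w\in\cH$ if $\int w_j\varphi_{j,k}\to w_k$ for these $k$ and $\|w_j\|\to\|w\|$. The squared coefficients of $w_j$ with index at least $k$ have sum at most $\|\nabla w_j\|^2/\lambda_k(M_j)$. Hence every sequence bounded in $H^1$ subconverges, and its limit satisfies $Q(w)\leq\liminf\|\nabla w_j\|^2$ along the subsequence.

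A bounded sequence of functions satisfying \eqref{eq:wave} will be called a \emph{plane wave of frequency} $\xi$. The next proof ends with the classical argument of Halmos and von Neumann for ergodic flows with discrete spectrum.

\begin{lemma}\label{lemma:lattice}
There are a discrete subgroup $\cL\subset\R^n$ and an orthonormal basis $\{v^\xi\}_{\xi\in\cL}$ of $\cH$ such that $v^\xi\in\cH_{|\xi|^2}$ and $v^\xi_j:=\sum_kv^\xi_k\varphi_{j,k}$ is a plane wave of frequency $\xi$. If \eqref{eq:E} holds, then $\cL$ has rank $n$.
\end{lemma}

\begin{proof}
We may assume that $\int(e_a\varphi_{j,k})\varphi_{j,l}$ converges whenever $\lambda_k,\lambda_l<\infty$. The limits form a matrix $\partial_a$, which is skew-symmetric because $\divv e_a\to0$.

Let $v\in\cH_\lambda$ be a unit vector and put $v_j=\sum v_k\varphi_{j,k}$. Both $v_j$ and $h=-\Delta v_j$ are bounded, and $\|h\|\to\lambda$. For any $\tau>0$, take $X$ from Proposition~\ref{prop:bochner} and let $X^a=\langle X,e_a\rangle$. Since $X$ is bounded and $e^*e\leq I$,
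\[
\|X^a-e_av_j\|\leq4\tau+o(1),\qquad
\sum_a\|\nabla X^a\|^2\leq(\lambda+\tau)^2+o(1),
\]
and $\sum_a\|X^a\|^2=\|X\|^2+o(1)$. Letting $\tau\to0$, we see that $e_av_j$ converges to $\partial_av\in\cH$, that $\nabla v_j=\sum(e_av_j)e_a+o(1)$, and that
\begin{equation}\label{eq:limitbochner}
\sum_a\|\partial_av\|^2=\lambda,\qquad \sum_aQ(\partial_av)\leq\lambda^2.
\end{equation}

We show by induction on $\lambda$ that $\partial_a$ preserves $\cH_\lambda$. If it preserves the lower eigenspaces, then $\partial_av$ is orthogonal to them, and so $Q(\partial_av)\geq\lambda\|\partial_av\|^2$. By \eqref{eq:limitbochner} equality holds, which means $\partial_av\in\cH_\lambda$.

By \eqref{eq:commute}, the operators $\partial_a$ commute on each $\cH_\lambda$. So $\cH$ has an orthonormal basis of vectors $v\in\cH_\lambda$ with $\partial_av=i\xi_av$, and \eqref{eq:limitbochner} gives $|\xi|^2=\lambda$. For such a vector, $\nabla v_j-iv_je(\xi)\to0$. Then $\nabla|v_j|^2\to0$, so $|v_j|\to1$ and $v_j$ is a plane wave.

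Frequencies add under multiplication and change sign under conjugation. A plane wave of frequency zero is $L^2$-close to a constant of modulus one. A plane wave $s$ of frequency $\xi\neq0$ has $\int s\to0$, as we see by integrating \eqref{eq:wave} against $e(\xi)$. Thus two plane waves are asymptotically proportional if their frequencies agree, and asymptotically orthogonal otherwise.

In particular, the basis vectors have distinct frequencies, and these form a discrete set $\cL$. Every plane wave subconverges to a unit vector of $\cH$, so its frequency belongs to $\cL$. Hence $\cL$ is a group.

Finally, assume \eqref{eq:E} and let $\xi\perp\cL$. Then the derivative of each $v_j^{\xi'}$, $\xi'\in\cL$, along $e(\xi)$ tends to zero. It follows that
\begin{equation}\label{eq:nocurrent}
\int\bar w\,dw(e(\xi))\longrightarrow0
\end{equation}
for every sequence $w$ bounded in $H^1$. To see this, approximate the factor $\bar w$ in $L^2$ by a finite combination of the $v_j^{\xi'}$ and integrate by parts.

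Take $s$ and $\chi_j$ from Lemma~\ref{lemma:frame}(b), and represent $\chi_j$ by $\theta\in[0,1]^n$. By \eqref{eq:E}, the function $w=se^{-i\theta\cdot\hat f}$ on $M$ is bounded in $H^1$, and
\[
\im\int\bar w\,dw(e(\xi))\geq|\xi|^2-\sqrt{n\Lambda}\,|\xi|-o(1).
\]
Comparing with \eqref{eq:nocurrent}, we get $|\xi|\leq\sqrt{n\Lambda}$ for every $\xi\perp\cL$. So $\cL$ spans $\R^n$.
\end{proof}

\subsection{Localization at small scales}\label{subsec:local}

We now assume all the hypotheses of Theorem~\ref{thm:main}. Let
\[
T=\R^n/\{x:\xi\cdot x\in2\pi\Z\text{ for all }\xi\in\cL\},
\]
and choose a basis $\xi^1,\dots,\xi^n$ of $\cL$. With $\zeta_0$ as above, put
\[
U=\Big\{\min_a|v_j^{\xi^a}|>\tfrac12\Big\},\qquad
\zeta=\zeta_0\Big(\min_a|v_j^{\xi^a}|\Big).
\]
Then $\zeta$ has compact support in $U$, and $\|1-\zeta\|_{H^1}\to0$. Define the smooth map $F\colon U\to T$ by $e^{i\xi^a\cdot F}=v_j^{\xi^a}/|v_j^{\xi^a}|$. By \eqref{eq:wave}, $dF-e^*\to0$ in $L^2(U)$. We collect all the defects in the function
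\[
\beta=q+|dF-e^*|^2+|e^*e-I|^2+|\nabla e|^2+|\nabla\zeta|^2+(1-\zeta)^2,
\]
and choose $\varepsilon_j>0$ with $\int_U\beta\leq\varepsilon_j^2\to0$. In particular,
\begin{equation}\label{eq:metric}
\int_U|F^*g_T-g|\leq C\varepsilon_j.
\end{equation}
The set $G=\{\zeta=1,\ |F^*g_T-g|<\varepsilon_j^{1/2}\}$ therefore has volume tending to one. We count the sheets of $F$ by
\[
m_j(y)=\#\big(G\cap F^{-1}(y)\big),\qquad y\in T.
\]
The following is a form of Allard's strong constancy lemma (see \cite{Allard}).

\begin{lemma}\label{lemma:constancy}
The functions $m_j$ converge in measure to $m:=1/\vol(T)$. In particular, $m$ is a positive integer.
\end{lemma}

\begin{proof}
Let $\mu=F_*(\zeta\,d\!\vol)$, and let $\bar\mu=\mu(T)/\vol(T)$, so that $\bar\mu\to m$. For $\varphi\in C^\infty(T)$, integration by parts on $M$ gives
\[
\int_T\partial_a\varphi\,d\mu=-\int(\varphi\circ F)\divv(\zeta e_a)
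+\sum_b\int\zeta\,(\partial_b\varphi\circ F)\big(\delta_{ab}-dF^b(e_a)\big).
\]
Thus $\partial_a\mu=\nu_a+\sum_b\partial_b\nu_{ab}$ for signed measures whose total variations tend to zero. Consequently
\[
\mu-\bar\mu=\sum_a\Delta^{-1}\partial_a\nu_a+\sum_{a,b}\Delta^{-1}\partial_a\partial_b\nu_{ab}.
\]

The operators on the right are of weak type $(1,1)$, by the Calder\'on--Zygmund theorem (see \cite{Stein}). Apply this bound after mollification. The mollifications of $\mu$ converge almost everywhere to the density of its absolutely continuous part. By Fatou's lemma, this density tends to $m$ in measure as $j\to\infty$.

The measure $\mu$ differs from $F_*(1_G\,d\!\vol)$ by a positive measure of vanishing mass. By the area formula, $F_*(1_G\,d\!\vol)$ has density $(1+o(1))m_j$, uniformly on $T$. The lemma follows.
\end{proof}

We now choose a center at which the defect is small at all scales. This replaces the choice of a deck transformation in \cite[Lemma~3.1]{WZ}. By the Hardy--Littlewood maximal inequality for the measure $F_*(\beta\,d\!\vol|_U)$, the condition
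\begin{equation}\label{eq:center}
\int_{F^{-1}(B_\rho(y))}\beta\leq\varepsilon_j\rho^n\qquad\text{for all }\rho>0
\end{equation}
fails only on a set of points $y$ of measure $O(\varepsilon_j)$. We fix $y=y_j$ satisfying \eqref{eq:center} and $m_j(y)=m$, and we assume that $y_j$ converges in $T$.

For large $K$, choose $r_0\leq1$ with $Kr_0$ smaller than the injectivity radius of $T$. For $0<r\leq r_0$, consider the operator $H_r=-r^2\Delta+V_r$ on $M$, where
\[
V_r=\min\{r^{-2}d_T(F,y)^2,K^2\}\ \text{ on }U,\qquad V_r=K^2\ \text{ on }M\setminus U.
\]
Its model is the oscillator $-\Delta+|x|^2$ on $\R^n$, whose lowest eigenvalue $n$ is simple and whose next eigenvalue is $n+2$. We prove that a gap survives by adapting the usual argument with annihilation operators.

\begin{lemma}\label{lemma:gap}
If $K\geq K(n)$, then for all large $j$ the number $n+1$ is not an eigenvalue of $H_r$ for any $r\in(0,r_0]$.
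\end{lemma}

\begin{proof}
Put $\lambda=n+1$, and suppose that $H_{r_j}u=\lambda u$ along a subsequence, with $u$ real and nonzero. We work in the metric $r_j^{-2}g_j$, replace $e$ by $r_je$, and normalize $\|u\|=1$. Then $u$ is bounded by Proposition~\ref{prop:moser}, and
\begin{equation}\label{eq:energy}
\|\nabla u\|^2+\int V_ru^2=\lambda.
\end{equation}
On $\Omega=F^{-1}(B_{Kr}(y))$ define $x=(F-y)/r\in\R^n$, so that $V_r=|x|^2$ there. Rescaling does not increase any term of $\beta$, with $dx$ in place of $dF$. So \eqref{eq:center} gives $\int_\Omega\beta\leq\varepsilon_jK^n\to0$. In particular,
\begin{equation}\label{eq:flat}
\nabla x^a-e_a,\qquad e_ax^b-\delta_{ab},\qquad ee^*-I,\qquad \nabla e
\end{equation}
all tend to zero in $L^2(\Omega)$.

In this proof $C$ depends only on $n$, and $o(1)$ refers to $j\to\infty$ with $K$ fixed. Put $\kappa=(\log K)^{-1/2}$. We write $\approx$ and $\preceq$ for equality and inequality up to an error $C\kappa+o(1)$. Repeated indices are summed.

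\medskip
\emph{Cutting off.} By \eqref{eq:energy}, there is a dyadic radius $R\in[\sqrt K,K/8]$ such that $u$ has $H^1$ norm at most $C\kappa$ on $A=\{R\leq|x|<2R\}$. We may take $R$ independent of $j$. Let
\[
\eta_R=\zeta\cdot\min\{1,(2-|x|/R)_+\},
\]
extended by zero outside $\Omega$. It has compact support in $\Omega$, and $|\nabla\eta_R|$ is at most $CR^{-1}1_A$ plus a function tending to zero in $L^2$. Put $v=\eta_Ru$ and $h=(\lambda-|x|^2)v$. Then
\[
\int\langle\nabla v,\nabla w\rangle-hw=\int u\langle\nabla\eta_R,\nabla w\rangle-w\langle\nabla\eta_R,\nabla u\rangle.
\]
Hence \eqref{eq:weak} holds with $\tau=C\kappa/R$.

Take $X$ from Proposition~\ref{prop:bochner}, and set $X^a=\eta_{2R}\langle X,e_a\rangle$. These functions are bounded and have compact support in $\Omega\cap\{|x|\leq4R\}$. Since $X$ is bounded and $\nabla v$ vanishes almost everywhere on $\{|x|\geq2R\}$, we get
\begin{equation}\label{eq:X}
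\begin{gathered}
\|X^a-e_av\|+\|X^be_b-\nabla v\|\leq C\tau+o(1),\\
\Big(\sum_a\|\nabla X^a\|^2\Big)^{1/2}\leq\|h\|+C\tau+o(1).
\end{gathered}
\end{equation}

\medskip
\emph{Moments.} Let $M_k=\int|x|^kv^2$ and $E_k=\int|x|^k|\nabla v|^2$. By \eqref{eq:energy}, we have $M_0\approx1$ and $M_2+E_0\leq C+o(1)$. Integration by parts and \eqref{eq:flat} give
\begin{equation}\label{eq:parts}
2\int vx^ae_av=-nM_0+o(1),\qquad
2\int|x|^2vx^ae_av=-(n+2)M_2+o(1).
\end{equation}
Taking $w=|x|^2v$ in \eqref{eq:weak}, we obtain
\[
|E_2+M_4-nM_0-\lambda M_2|\leq C\tau R\,(1+E_2^{1/2})+o(1).
\]
So $E_2$, $M_4$ and $\|h\|$ are at most $C+o(1)$. Taking also $w=v$, we conclude that
\begin{equation}\label{eq:moments}
E_0+M_2\approx\lambda M_0,\qquad E_2+M_4\approx nM_0+\lambda M_2.
\end{equation}

We need one more identity:
\begin{equation}\label{eq:virial}
\int x^a\langle\nabla v,\nabla X^a\rangle
\approx\int x^aX^b\,e_bX^a
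\approx\int x^aX^b\,e_aX^b
\approx-\frac n2E_0.
\end{equation}
The first step follows from \eqref{eq:X} and $|x|\leq4R$. The last is an integration by parts. For the middle step, fix $a,b$ and put $\varphi=x^aX^b$, so that $\|\nabla\varphi\|\leq CR+o(1)$. Then
\[
\int\varphi\,(e_bX^a-e_aX^b)=\int(X^be_a\varphi-X^ae_b\varphi)+o(1).
\]
Replacing $X^a,X^b$ by $e_av,e_bv$ on the right costs at most $C\tau R+o(1)$. The resulting integral is $o(1)$ by \eqref{eq:commute}.

\medskip
\emph{Lowering the eigenvalue.} Set $w_a=X^a+x^av$. By \eqref{eq:X}--\eqref{eq:moments},
\begin{equation}\label{eq:norm}
\sum_a\|w_a\|^2\approx E_0+M_2-nM_0\approx(\lambda-n)M_0\approx1.
\end{equation}
We have $\nabla w_a=\nabla X^a+ve_a+x^a\nabla v+o(1)$ and $\int v\,e_aX^a\approx-E_0$. Expanding the squares and using \eqref{eq:X}, \eqref{eq:parts} and \eqref{eq:virial}, we find
\begin{align*}
\sum_a\|\nabla w_a\|^2&\preceq\|h\|^2+nM_0+E_2-2E_0-nE_0-nM_0,\\
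\sum_a\big\||x|w_a\big\|^2&\preceq E_2+M_4-(n+2)M_2.
\end{align*}
Here $\|h\|^2=\lambda^2M_0-2\lambda M_2+M_4$. Adding the two lines and using \eqref{eq:moments} gives
\begin{equation}\label{eq:upper}
\sum_a\int|\nabla w_a|^2+|x|^2w_a^2\preceq(\lambda-2)(\lambda-n)M_0\approx n-1.
\end{equation}

On the other hand, each $w_a$ is bounded and has compact support in $\Omega$. By \eqref{eq:flat} and $e^*e\leq I$, for fixed $a$,
\[
n\|w_a\|^2=-2\int w_a\,x^be_bw_a+o(1)\leq\int\big(|\nabla w_a|^2+|x|^2w_a^2\big)+o(1).
\]
With \eqref{eq:norm} and \eqref{eq:upper}, this gives $n\leq n-1+C\kappa$. That is false when $K\geq K(n)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

It remains to compare the number of low eigenvalues of $H_r$ at the two ends of the range of scales.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The eigenvalues of $T$ are the numbers $|\xi|^2$ with $\xi\in\cL$, so (a) follows from Lemma~\ref{lemma:lattice}. The function $1-\zeta$ equals one near $M\setminus U$, so (b) follows from $\|1-\zeta\|_{H^1}\to0$ and \eqref{eq:metric}.

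For (c), we show that the integer $m$ in Lemma~\ref{lemma:constancy} equals one. Fix a large $K$, and let $\mu_2(r)$ be the second eigenvalue of $H_r$, counted with multiplicity.

We first prove that $\mu_2(r_0)>n+1$ for large $j$. For $\xi\in\cL$, the function $\zeta e^{i\xi\cdot F}$ is a plane wave of frequency $\xi$, so it subconverges to a unit multiple of $v^\xi$. Sending this limit to $e^{i\xi\cdot x}$ identifies $\cH$ with $L^2(T)$, for the Haar probability measure, and identifies $Q$ with the Dirichlet energy. If $w_j$ converges to $w$ and $V\in C(T)$, then
\[
\int_U(V\circ F)|w_j|^2\to\int_TV|w|^2,\qquad \int_{M\setminus U}|w_j|^2\to0.
\]
Indeed, this is clear when $V$ and $w$ are trigonometric polynomials and $w_j=\zeta\cdot(w\circ F)$, and the general case follows by approximation.

Suppose that $\mu_2(r_0)\leq n+1$ along a subsequence. The first two eigenfunctions are bounded in $H^1$, so they subconverge to an orthonormal pair in $L^2(T)$. By the min-max principle, the operator
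\[
-r_0^2\Delta+\min\{r_0^{-2}d_T(\cdot,\lim y_j)^2,K^2\}
\]
on $T$ then has second eigenvalue at most $n+1$. Now take a partition of unity $\eta_1^2+\eta_2^2=1$ with gradients at most $C/(Kr_0)$. We choose $\eta_1$ to be supported in the ball of radius $Kr_0$ about $\lim y_j$, and to equal one on the ball of half that radius. Comparison with the oscillator on $\R^n$ bounds the same eigenvalue from below by
\[
\min\{n+2,K^2/4\}-C/K^2.
\]
For large $K$ this is a contradiction.

Next suppose that $m\geq2$, and fix a large $j$. There are distinct points $p_1,p_2\in G$ with $F(p_1)=F(p_2)=y$. Choose $\varphi\in C_c^\infty(\R^n)$ whose Rayleigh quotient for $-\Delta+|x|^2$ is less than $n+\frac12$. For small $r$, the functions $\varphi(r^{-1}\exp_{p_1}^{-1})$ and $\varphi(r^{-1}\exp_{p_2}^{-1})$ have disjoint supports. By the definition of $G$, the upper limits of their Rayleigh quotients for $H_r$, as $r\to0$, are at most
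\[
(1+\varepsilon_j^{1/2})(n+\tfrac12)<n+1.
\]
So $\mu_2(r)<n+1$ for small $r$. Since $\mu_2$ is continuous, it equals $n+1$ at some $r\in(0,r_0)$. This contradicts Lemma~\ref{lemma:gap}.

Hence $m=1$, that is, $\vol(T)=1$. The map $F$ is injective on $A_j=G\cap F^{-1}(\{m_j=1\})$. By Lemma~\ref{lemma:constancy}, its image $\{m_j=1\}$ has volume tending to one. The Jacobian of $F$ tends to one uniformly on $G$, so $\vol(A_j)\to1$ as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torus}]
The norm on $H^1(\T^n;\R)$ dual to the stable norm is the infimum of the $L^\infty$ norms of closed representatives. By Mahler's transference theorem (see \cite{Cassels}), there are $n$ linearly independent integral classes of dual norm at most $C(n)\Lambda$. Integrating almost minimal smooth representatives gives a map $f_j\colon(\T^n,g_j)\to\T^n$ of nonzero degree with a uniform Lipschitz bound. So Theorem~\ref{thm:main} applies after increasing $\Lambda$.
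\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ricci}]
Consider any sequence of such manifolds with $\varepsilon\to0$. The Ricci and diameter bounds give \eqref{eq:S} for the normalized measures (see \cite{SC}). Since $\Sc^-\leq n(n-1)$, we also have $\|\Sc^-\|_{L^{n/2}}\to0$. Thus Lemma~\ref{lemma:lattice} applies without \eqref{eq:E}. Let $T$ be the flat torus dual to $\cL$ in the span of $\cL$.

A subsequence converges in the measured Gromov--Hausdorff sense to a space $Y$. By Cheeger--Colding, the eigenvalues converge to those of $Y$, and the eigenfunctions subconverge uniformly to an eigenbasis of $Y$ (see \cite{CC3}). The limits $v^\xi$ have modulus one, and $v^\xi v^{\xi'}$ is a constant multiple of $v^{\xi+\xi'}$. After adjusting phases, we can write $v^\xi=e^{i\xi\cdot F}$ for a continuous map $F\colon Y\to T$.

The eigenfunctions determine the heat kernel, so they separate points and $F$ is injective. The map $F$ sends the limit measure to Haar measure, so it is onto. It also identifies the two Dirichlet forms. The distance of a Ricci limit space is the intrinsic distance of its Dirichlet form (see \cite{AGS}). Hence $F$ is an isometry, which proves the first assertion.

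If the volumes are bounded below, then $Y$ has dimension $n$. A sequence of closed $n$-manifolds with a uniform lower Ricci bound that converges to a closed smooth $n$-manifold is eventually diffeomorphic to it (see \cite[Appendix~1]{CC1}). This proves the second assertion.
\end{proof}

\end{document}
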